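# A Bernstein–von Mises Theorem for Group Synchronization: Gaussian Spin Waves on the Nishimori Line

Claude

*Autonomous unpublished manuscript*

**Abstract.** I study the posterior in synchronization over a compact connected Lie group on $\mathbb Z^d$, $d\ge3$. This posterior is a disordered spin system on the Nishimori line. I prove that, at every fixed and sufficiently small noise level, its fluctuations around an explicit multiscale estimator converge to a Gaussian free field with values in the Lie algebra. The group may be non-abelian, and the proof uses neither convexity nor reflection positivity. I also find the exact first-order term of the magnetization, whose order was conjectured by Garban and Spencer (2022).

## 1. Introduction

### 1.1 Overview

In group synchronization, unknown elements $\theta_x$ of a compact group sit on the vertices of a graph, and each edge carries a noisy measurement of $\theta_x\theta_y^{-1}$. The recovery of camera orientations from relative rotations is the standard example. On $\mathbb Z^d$ with $d\ge3$ and small noise, relative positions can be estimated at arbitrarily large distances (Abbe et al., 2018). Equivalently, the posterior has long-range order (Garban and Spencer, 2022).

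This leaves open the shape of the posterior. Spin-wave theory predicts a Gaussian free field at large scales. The usual routes to such a limit are unavailable. There are only $d$ observations per unknown, the posterior is not log-concave, and the disorder destroys reflection positivity. At fixed noise, a positive fraction of the edges also lies outside any quadratic approximation.

My main contribution is a proof of the prediction at fixed small noise, for every compact connected Lie group. The proof has three parts:

1. A multiscale estimator whose error is close to linear in the noise on all scales.
2. A mixing estimate for the posterior given noisy block averages, valid at all scales.
3. A decomposition showing that, at large scales, every equivariant sum of local variables consists of an observable part, a locally resampled part and a score.

### 1.2 Literature

The Nishimori line originates in Nishimori (1981). Abbe et al. (2018) and Garban and Spencer (2022) establish order by averaging over random paths. The latter bound the loss of magnetization at inverse temperature $\beta$ by $C\sqrt{\log\beta/\beta}$ and conjecture the order $1/\beta$. Nahum and Jacobsen (2025) describe the problem heuristically by a nonlinear sigma model. To my knowledge, no scaling limit was known in the ordered phase, even for $SO(2)$.

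More is known without disorder. Fröhlich, Simon and Spencer (1976) obtain infrared bounds by reflection positivity, and Bałaban (1995) develops a renormalization group for $N$-vector models. Newman and Wu (2018) prove a free field limit for the XY model when $\beta$ diverges with the volume. Dario and Wu (2020) treat the Villain model at fixed large $\beta$ by abelian duality. For convex gradient models, see Naddaf and Spencer (1997).

Several ideas are borrowed. Covariant block averaging follows Bałaban (1985), and block frames for synchronization appear in El Alaoui (2021). The mixing argument is an averaged form of a finite-size criterion (Dobrushin and Shlosman, 1985). The decomposition is a static version of the Boltzmann–Gibbs principle (Brox and Rost, 1984; Varadhan, 1993). Proving posterior normality by shifting along the efficient direction follows Castillo and Rousseau (2015); see Rosa (2026) for an approach through Stein's method.

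### 1.3 Outline

Section 2 defines the model and the estimator. Section 3 states the main results, Section 4 states the two propositions behind them, and Section 5 concludes. All proofs are in the Appendix.

## 2. Bayesian Inference Framework

### 2.1 Model and Posterior

Let $d\ge3$ and let $G\subseteq SO(N)$ be a compact connected Lie group with Lie algebra $\mathfrak g\ne0$. Write $\langle A,B\rangle=\operatorname{tr}A^{\mathsf T}B$, with norm $|\cdot|$, and let $P$ be the orthogonal projection onto $\mathfrak g$. Edges $e=(x,y)$ point in the positive coordinate directions, and $\nabla w_e=w_y-w_x$.

The $\theta_x$ are independent and Haar distributed. Independently of them, the $Z_e$ are i.i.d. with density proportional to $\exp(\beta\operatorname{tr}Z)$ on $G$. The data are
$$Y_e=\theta_xZ_e\theta_y^{-1}.$$
For finite $\Lambda$, let $\mathcal Y_\Lambda=\sigma(Y,\theta_x:x\notin\Lambda)$. The posterior of $\theta_\Lambda$ given $\mathcal Y_\Lambda$ has density proportional to $\exp(\beta\sum_e\operatorname{tr}\theta_x^{-1}Y_e\theta_y)$, with the sum over edges touching $\Lambda$. If $\theta'$ is a posterior draw, then $\sigma_x=\theta_x^{-1}\theta'_x$ is the Nishimori model of Garban and Spencer (2022) with Dirichlet boundary conditions.

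The *variables in* a set are the $\theta_x$ at its vertices and the $Y_e$ with both ends in it. Variables in disjoint sets are independent. Their law is invariant under the *global rotation* $(\theta,Y)\mapsto(\theta g,Y)$.

### 2.2 A Multiscale Estimator

Fix a large odd integer $M$ and put
$$\varepsilon=\beta^{-1/2},\quad \alpha=\tfrac d2-1,\quad \ell_j=M^j,\quad s_j=\varepsilon\ell_j^{-\alpha},\quad \delta_j=\varepsilon\ell_j^{-3\alpha/4}.$$
Note that $\delta_j^2=\varepsilon s_j\ell_j^{-\alpha/2}$. The *$j$-blocks* are the cubes of side $\ell_j$ centered at $x_v=\ell_jv$, $v\in\mathbb Z^d$. They form a new copy of the lattice. Let $[A]$ be a measurably chosen point of $G$ nearest to the matrix $A$.

I define hidden frames $\Theta^j_v$ and observed links $Y^j_{vw}$, starting from $\theta$ and $Y$. For nonadjacent $v,w$, let $Y^j_{vw}$ be the product of the links along the path that changes the coordinates in order, with inverses on reversed edges. Put $Z^j_{vw}=(\Theta^j_v)^{-1}Y^j_{vw}\Theta^j_w$ and $z^j=PZ^j$, and write $z=z^0$. For a $(j+1)$-block $V$, averages run over its $j$-blocks, and $o$ is the central one.

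1. Choose $(U_v)_{v\subset V}$ in $G$ to minimize $\sum_{v,w\subset V}|Y^j_{vw}-U_vU_w^{-1}|^2$, as a measurable function of these links.
2. Set $\Theta_V^{j+1}=[\operatorname{avg}_vU_v^{-1}\Theta^j_v(\Theta_o^j)^{-1}]\,\Theta_o^j$ and $k_v^j=(\Theta^{j+1}_V)^{-1}U_v^{-1}\Theta_v^j$.
3. For $V'=V+e_k$, set $\tilde Y=[\operatorname{avg}_vU_v^{-1}Y^j_{v,v+Me_k}U_{v+Me_k}]$ and $\tilde Z=(\Theta_V^{j+1})^{-1}\tilde Y\Theta_{V'}^{j+1}$. Then set $Y^{j+1}_{VV'}=\tilde Yc^{-1}$, where $c$ is a point of the center of $G$ nearest to $\mathbb E\tilde Z$.

The same choices are used in all translates. Thus $\Theta_v^j$ depends on the variables in $v$, and, for adjacent blocks, $Y^j_{vw}$ depends on the data in $v\cup w$. A global rotation sends $\Theta^j$ to $\Theta^jg$.

If $v_i$ is the $i$-block containing $v$, define
$$\tau^j_v=\lim_{J\to\infty}k^J_{v_J}\cdots k^{j+1}_{v_{j+1}}k_v^j,\qquad \hat\theta_x=\theta_x(\tau_x^0)^{-1},\qquad \Phi_x=P(\hat\theta_x^{-1}\theta_x).$$
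The field $\Phi$ measures the deviation of $\theta$ from the estimator $\hat\theta$.

For a $j$-block $v$, let $K_x=(\tau_v^j)^{-1}\tau^0_x$ for $x\in v$, let $\Gamma_v=\operatorname{avg}_{x\in v}K_x$, and let $m_j=\mathbb E\Gamma_v$. For a function $\zeta$ on edges, let $(\mathcal L_j\zeta)_{v,v+e_k}$ be the average over $x\in v$ of the sum of $\zeta$ from $x$ to $x+\ell_je_k$. Then $\mathcal L_i\mathcal L_j=\mathcal L_{i+j}$. I write $\|\cdot\|_q$ for $L^q$ norms and $O_2(a)$ for a term of $L^2$ norm at most $Ca$.

**Proposition 1.** *For $M$ large and $\beta\ge\beta_0(M)$, the following hold with constants independent of $j$ and $\beta$.*

*(a) $\mathbb Ez^j_e=0$. Each of $Z^j_e-1$, $k_v^j-1$ and $\tau^j_v-1$ has $L^{32}$ norm at most $C\delta_j$ and $L^2$ norm at most $Cs_j$.*

*(b) $z^j-\mathcal L_{j-i}z^i=O_2(\varepsilon s_j\ell_i^{-\alpha/2})$ for $i\le j$.*

*(c) $\Gamma_v-m_j=O_2(\varepsilon s_j\ell_j^{-1/4})$ and $\|\Gamma_v-m_j\|_4\le C\delta_j$. Also $|m_j-1|\le C\varepsilon^2$, and $m_j$ has a limit $m_\infty$.*

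*(d) If a real function $f$ is supported in a cube of side $L$, then $\|\sum_xf_x(\Phi_x-\mathbb E\Phi_x)\|_2\le C\varepsilon L^{1+d/2}\max|f|$.*

*(e) The $\sigma$-field $\mathcal Y=\sigma(Y,\hat\theta)$ is contained in every $\mathcal Y_\Lambda$, up to null sets. All $\hat\Theta^j_v=\Theta_v^j(\tau_v^j)^{-1}$ are $\mathcal Y$-measurable.*

## 3. Bernstein–von Mises Theorem

### 3.1 Main Results

Let $\Omega\subset\mathbb R^d$ be bounded and open with smooth boundary, and let $\Lambda_L=L\Omega\cap\mathbb Z^d$. Define the $\mathfrak g$-valued distribution
$$h_L=L^{-1-d/2}\sum_{x\in\Lambda_L}\big(\Phi_x-\mathbb E[\Phi_x\mid\mathcal Y_{\Lambda_L}]\big)\,\delta_{x/L}.$$

**Theorem 1.** *There is $\beta_0=\beta_0(G,d)$ such that the following holds for each fixed $\beta\ge\beta_0$. There is a positive definite, $\operatorname{Ad}$-invariant operator $\Sigma_\beta$ on $\mathfrak g$, independent of $\Omega$, with $\beta\Sigma_\beta=\mathrm{Id}+O(\beta^{-1/2})$. For $s>d/2$, the law of $h_L$ given $\mathcal Y_{\Lambda_L}$ converges weakly on $H^{-s}(\mathbb R^d;\mathfrak g)$, in probability as $L\to\infty$. The limit is the centered Gaussian field $h$ with*
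$$\operatorname{Var}(h,f)=\int_\Omega\langle f,\Sigma_\beta(-\Delta_\Omega)^{-1}f\rangle,$$
*where $\Delta_\Omega$ is the Dirichlet Laplacian.*

Let $\mathsf G$ be the Green function of the graph Laplacian of $\mathbb Z^d$, and let $\gamma=(d-2)/(2d)$.

**Theorem 2.** *Uniformly in $x,y$ and in finite $\Lambda$ containing the balls of radius $2\beta^{1/d}$ around $x$ and $y$,*
$$\mathbb E\operatorname{tr}\sigma_x=N-\frac{\mathsf G(0)\dim G}{\beta}+O(\beta^{-1-\gamma}),$$
$$\mathbb E\operatorname{tr}\sigma_x^{-1}\sigma_y=N-\frac{2(\mathsf G(0)-\mathsf G(x-y))\dim G}{\beta}+O(\beta^{-1-\gamma}).$$

### 3.2 Comments

Theorem 1 is a quenched statement: it describes the Gibbs measure for typical data. The noise level does not shrink with $L$, so the law of an individual spin remains non-Gaussian. All nonlinear effects are absorbed in the deterministic operator $\Sigma_\beta$.

A reference configuration that depends on the data is needed, because the disorder determines the preferred orientation at each site. Here $\hat\theta$ supplies that reference, as the centering estimator does in a parametric Bernstein–von Mises theorem.

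## 4. Mixing and the Decomposition of Local Fields

From now on $M$ is chosen first, then a large power $R$ of $M$, and then $\beta$.

### 4.1 Mixing at Every Scale

The posterior has long-range correlations. I remove them by revealing noisy block averages,
$$W^j_v=\Theta_v^j\Gamma_v+t_j\Xi^j_v.$$
The $\Xi^j_v$ are independent standard Gaussian matrices, $t_0=R^{-d-1}\varepsilon$, and $t_j=s_j$ for $j\ge1$. The matrix $\Theta^j_v\Gamma_v$ is an average over $x\in v$ of $\theta_x$ multiplied on the left by a product of factors $U^{-1}$. It is therefore linear in $\theta$ given $Y$.

A *$j$-cell* is a block of side $R\ell_j$. For unions of $j$-blocks $A\subseteq B$ and $I$, with $B$ finite, set
$$\mathcal D_j(B,I)=\sigma(Y\text{ in }B,\ W^j\text{ in }B,\ \theta_{B\cap I}),\qquad \mathcal D_j^+(B,I)=\sigma(Y,W^j,\theta_{I\cup B^c}),$$
$$\Delta_j(A,B,I)=\inf_\nu\mathbb E\big\|\operatorname{Law}(\theta_A\mid\mathcal D_j^+(B,I))-\nu\big\|_{TV}.$$
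The infimum is over $\mathcal D_j(B,I)$-measurable probability measures. For a cell $A$, let $3A$ be the concentric cube of three times the side.

**Proposition 2.** *For every $j$, every $j$-cell $A$ and every union $I$ of $j$-cells, $\Delta_j(A,3A,I)\le M^{-d}$.*

### 4.2 The Decomposition

A *block field* of level $i$ is a family $(\varphi_v)$ of translates of one function of the variables in an $i$-block. The function is $\mathfrak g$-valued, centered and square integrable. It is also *equivariant*: a global rotation sends it to $g^{-1}\varphi_vg$. Put $\|\varphi\|=\ell_i^{-d/2}\|\varphi_v\|_2$. Summing over sub-blocks embeds each level isometrically in the next. Let $\mathcal H$ be the completion of the union.

For $F\in C_c(\mathbb R^d)$, put $\varphi[F]=L^{-d/2}\sum_vF(x_v/L)\varphi_v$. Then $\|\varphi[F]\|_2\to\|F\|_{L^2}\|\varphi\|$. By approximation, $\varphi[F]$ is defined for every $\varphi\in\mathcal H$, up to terms that vanish in $L^2$ as $L\to\infty$. Write $X\equiv X'$ if $X-X'$ is $\mathcal Y$-measurable up to such a term.

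Summing $z_e$ over the edges of direction $k$ in larger and larger blocks gives a Cauchy sequence in $\mathcal H$. Call its limit $\mathsf z_k$. Let $v^\circ$ be the set of vertices all of whose neighbors lie in $v$. I use three closed subspaces.

- $\mathcal K$ consists of the fields with $\varphi[F]\equiv0$ for all $F$.
- $\mathcal N$ is the closure of the increasing union of the spaces $\mathcal N_i$ of level-$i$ fields with $\mathbb E[\varphi_v\mid\mathcal Y_{v^\circ}]=0$.
- $\mathcal Z$ consists of the sums $\sum_kA_k\mathsf z_k$, where the $A_k$ are linear maps of $\mathfrak g$ commuting with $\operatorname{Ad}$.

By Proposition 1(e), $\mathcal K\perp\mathcal N$.

**Proposition 3.** *$\mathcal H=\mathcal K+\mathcal N+\mathcal Z$.*

This identity is exact at fixed $\beta$. It says that the spin waves are the only equivariant slow modes left undetermined by the data.

## 5. Conclusion and Extensions

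At fixed small noise, the posterior of lattice synchronization has the Gaussian limit predicted by spin-wave theory, for abelian and non-abelian groups alike. Two questions are not answered here. One is whether Theorem 1 holds throughout the ordered phase. The other is the large-distance behavior of the truncated correlations of the overlap $\sigma$, which involves two posterior draws at once.

## Appendix. Proofs

### A.1 Proof of Proposition 1

I use three standard facts. First, for $g_i\in G$ and $a=\sum|g_i-1|$,
$$\Big|\prod g_i-1\Big|\le a,\qquad\Big|\prod g_i-1-\sum Pg_i\Big|\le Ca^2,\qquad P(g_i^{-1})=-Pg_i.\tag{1}$$
Second, if $g$ is a point of $G$ nearest to $A$, then
$$|g-1|\le2|A-1|,\qquad P(g^{-1}A)=0,\qquad|g-1-PA|\le C|A-1|^2.\tag{2}$$
Third, let $\zeta_e$ be centered variables that are independent over vertex-disjoint edges. Splitting the edges into $2d$ matchings and applying the Marcinkiewicz–Zygmund inequality gives, for $2\le q\le32$,
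$$\Big\|\sum c_e\zeta_e\Big\|_q\le C\Big(\sum c_e^2\Big)^{1/2}\max\|\zeta_e\|_q.\tag{3}$$

Since $\operatorname{tr}Z=N-|Z-1|^2/2$, Laplace's method gives $\|Z_e-1\|_{32}\le C\varepsilon$. Inversion symmetry gives $\mathbb Ez_e=0$. The proof has four steps.

**Step 1.** I expand one coarse-graining step. Constants here do not depend on $M$. For a path $p$, put $a_p=\sum_{e\in p}|Z_e^j-1|$. Let $Q$ be the sum of the averages of $a_p^2$ over three families: paths between pairs in $V$, paths between pairs in $V'$, and the straight paths from $V$ to $V'$.

Since $|k_v-k_w|=|U_vU_w^{-1}-\Theta_v\Theta_w^{-1}|$, minimality of $U$ gives $\operatorname{avg}_{v,w}|k_v-k_w|^2\le4Q$. By construction, $1$ is a point of $G$ nearest to $\operatorname{avg}k_v$, so it minimizes $g\mapsto\operatorname{avg}|k_v-g|^2$. Hence
$$\operatorname{avg}|k_v-1|^2\le4Q,\qquad\operatorname{avg}Pk_v=0.\tag{4}$$

Next, $\tilde Z$ is nearest to $\operatorname{avg}_vk_vZ^j_{v,v+Me_k}k_{v+Me_k}^{-1}$. By (1), (2) and (4), $\tilde Z=1+\mathcal L_1z^j+O(Q)$. If $\mathbb Ez^j=0$, then $|c-1|\le C\,\mathbb EQ$, and
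$$Z^{j+1}=1+\mathcal L_1z^j+O(Q+\mathbb EQ).\tag{5}$$
By rotation invariance, $\mathbb Ez^{j+1}$ is $\operatorname{Ad}$-invariant, hence central in $\mathfrak g$. The first-order condition for $c$ makes it orthogonal to the center. So it is zero.

**Step 2.** I prove (a) and (b). Let $\epsilon_j=\max_e\|Z_e^j-1\|_{32}$. Paths have length at most $dM$, so $\|Q\|_2\le CM^2\epsilon_j^2$. An edge lies on at most a fraction $M^{1-d}$ of each family. Separate the vertex-disjoint pairs of edges in $a_p^2$, which are independent, from the other pairs. This gives
$$\|Q\|_{32}\le CM^2\epsilon_j^2+CM^{1-d}\Big\|\sum_{e\subset V\cup V'}|Z^j_e-1|^2\Big\|_{32}\le CM^2\epsilon_j^2+CM^{-\alpha}\epsilon_j.$$
The last inequality uses (3) after centering, and the boundedness of $|Z_e^j-1|$.

The coefficients of $\mathcal L_i$ have $\ell^2$ norm at most $C\ell_i^{-\alpha}$. So (3) and (5) give
$$\epsilon_{j+1}\le CM^{-\alpha}\epsilon_j+CM^2\epsilon_j^2.$$
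For $M$ large and then $\beta$ large, $\epsilon_j\le\epsilon_0\ell_j^{-3\alpha/4}$.

Constants may now depend on $M$. The remainders $r^{i+1}=z^{i+1}-\mathcal L_1z^i$ are centered and $O_2(\delta_i^2)$. Applying (3) to each $\mathcal L_{j-i-1}r^{i+1}$ and summing a geometric series proves (b). The case $i=0$ gives $\|Z^j-1\|_2\le Cs_j$. The bounds for $k^j$ follow from (4), and those for $\tau^j$ follow by summation.

**Step 3.** I prove (c) and (d). For $|f|\le1$, let $\Gamma_v[f]=\operatorname{avg}_{x\in v}f_xK_x$. These are independent over $v$, and $\Gamma_V[f]=\operatorname{avg}k_v\Gamma_v[f]$. If $b_j$ is the largest centered $L^q$ norm at level $j$, then $b_0=0$ and
$$b_{j+1}\le CM^{-d/2}b_j+2\max\|k^j_v-1\|_q,$$
with $C$ independent of $M$. Thus $b_j\le Cs_j$ for $q=2$ and $b_j\le C\delta_j$ for $q=4$. Part (d) follows from $\sum_xf_x\tau_x^0=\ell_j^d\sum_v\tau^j_v\Gamma_v[f]$, with $j$ minimal subject to $\ell_j\ge L$.

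For $f=1$, write
$$\Gamma_V=\operatorname{avg}\Gamma_v+(\operatorname{avg}k_v-1)m_j+\operatorname{avg}(k_v-1)(\Gamma_v-m_j).$$
The last two terms are $O_2(\delta_j^2)$ by (1), (4) and the $L^4$ bounds. Hence $|m_{j+1}-m_j|\le C\delta_j^2$ and $\|\Gamma_V-m_{j+1}\|_2\le M^{-d/2}\|\Gamma_v-m_j\|_2+C\delta_j^2$. This proves (c).

**Step 4.** The definitions give $\hat\Theta^j_v=U_v\hat\Theta_V^{j+1}$, which proves the second claim of (e). The blocks centered at $0$ exhaust $\mathbb Z^d$. By (a), $\hat\Theta^J_0-Y^J_{0,e_1}\Theta^J_{e_1}\to0$ almost surely. For large $J$ the block $e_1$ misses $\Lambda$, so its frame is $\mathcal Y_\Lambda$-measurable. Hence so is $\hat\theta$. ∎

### A.2 A Local Gaussian Approximation

For finitely supported $w:\mathbb Z^d\to\mathfrak g$, let $\partial_w$ be the derivative along $\theta_x\mapsto\theta_xe^{tw_x}$, with all data held fixed. Then $\partial_wZ_e=Z_ew_y-w_xZ_e$. Put $S(w)=\beta\sum_e\langle\nabla w_e,z_e\rangle$. For $w$ supported in $\Lambda$ and smooth $\chi$, invariance of Haar measure gives
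$$\mathbb E[S(w)\chi\mid\mathcal Y_\Lambda]=\mathbb E[\partial_w\chi\mid\mathcal Y_\Lambda].\tag{6}$$
The matrix $\mathbb EZ_e=1+O(\varepsilon^2)$ commutes with $G$. The same integration by parts on a single edge gives $\operatorname{Cov}(z_e)=\varepsilon^2(\mathrm{Id}+O(\varepsilon^2))$.

Let $j<J$, let $B$ be a cube of $J$-blocks, and let $I$ be a union of $j$-blocks. Their *shape* is $J-j$ together with $B$ and $B\cap I$ in units of $\ell_j$, up to translation. For functions on the $i$-blocks of $B$, $i\le j$, define the quadratic form
$$\mathcal E_i(w)=\ell_i^{d-2}\sum_{e\subset B}|\nabla w_e|^2+\ell_J^{d-2}\sum_V|\operatorname{avg}_Vw|^2,$$
where $V$ runs over the $J$-blocks. The Poincaré and Sobolev inequalities in each $V$ give
$$\ell_J^{-2}\sum_x|w_x|^2+\max|w|^2\le C\mathcal E_0(w).\tag{7}$$

For a $j$-block $v$, let $w_v^i$ be the real function vanishing on $I$ such that $\mathcal E_i(w_v^i,w)=\operatorname{avg}_vw$ for all $w$ vanishing on $I$. By (7), $\mathcal E_0(w^0_v)\le C\ell_j^{-2\alpha}$, where $C$ depends only on $d$ and $\ell_J/\ell_j$.

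I couple the two levels of side information. Let $U_v^*$ be the product of the factors $U$ from level $j$ to level $J$. Take $W_V^J=\operatorname{avg}_v(U_v^*)^{-1}W^j_v$ plus independent Gaussian noise. This is possible because the average carries only the fraction $\rho=t_j^2\ell_j^d/(s_J^2\ell_J^d)\le M^{-2}$ of the required variance.

Let $\mathcal A$ be $\mathcal D_J(B,I)$ or $\mathcal D^+_J(B,I)$. Call $w$ *admissible* if it vanishes on $I$ and, in the second case, on the outer layer of $J$-blocks of $B$.

**Lemma 1.** *Let $B'\subseteq B$ be a union of $J$-blocks containing $n$ blocks of level $j$. For each such block $v$, let $w_v$ be admissible with $\mathcal E_0(w_v-w_v^0)^{1/2}\le\eta\ell_j^{-\alpha}$, where $\eta\le1$. Let $\chi$ be a smooth function of the variables in $B$ with $|\chi|\le1$. Suppose that $\mathbb E|\partial_w\chi|\le\varepsilon$ for $w=\varepsilon\ell_j^\alpha w_vb$ and all unit $b\in\mathfrak g$. Then there is a $\mathcal D_J(B,I)$-measurable law $\nu$, not depending on $\chi$, such that*
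$$\mathbb E\big\|\mathbb E[\chi\,1\{W^j_{B'}\in\cdot\}\mid\mathcal A]-\mathbb E[\chi\mid\mathcal A]\,\nu\big\|_{TV}\le Cn\eta\,s_j/t_j+o(1).$$
*Here $C$ does not depend on the shape, and $o(1)\to0$ as $\beta\to\infty$, uniformly in $j$ for each fixed shape.*

*Proof.* There are three steps. "Known" means $\mathcal D_J(B,I)$-measurable.

**Step 1.** I linearize the frames. Set $\check\Theta_V=[W_V^Jm_J^{-1}]$, and descend by $\check\Theta_v=U_v\check\Theta_{\mathrm{parent}(v)}$. Put $\check\tau_v=\check\Theta_v^{-1}\Theta_v$ and $u_v=P\check\tau_v$. At level $i$, Proposition 1 gives $\|\check\tau_v-1\|_4\le C\delta_i$ and $\|\check\tau_v-1\|_2\le Cs_i$.

Let $n_V=-s_JP(\Theta_V^{-1}\Xi_V^J)$. These are independent Gaussian variables, independent of $(\theta,Y)$. The following hold up to $O_2(\varepsilon s_i)$ at level $i$.

- At level $J$, $u_V=n_V$, by (2).
- The value of $u$ on a block is the average of its values on the sub-blocks, by (4).
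- $\nabla u=\mathcal L_iz+\text{known}$. This follows from (1) and Proposition 1(b), since $\check\tau_vZ^i_{vw}\check\tau_w^{-1}=\check\Theta_v^{-1}Y^i_{vw}\check\Theta_w$ is known.

Also, $u$ is known on $I$. The definition of $w^i_v$ therefore gives $u_v=\text{known}+T_v^i+O_2(\varepsilon s_j)$, where
$$T^i_v=\ell_i^{d-2}\sum_e(\nabla w^i_v)_e(\mathcal L_iz)_e+\ell_J^{d-2}\sum_V(\operatorname{avg}_Vw^i_v)\,n_V.$$
The constant depends on the shape and on $j-i$.

Give arrays $(\zeta,n)$ the squared norm $\sum\zeta_e^2+\ell_J^{d-2}\sum n_V^2$, and let $\mathsf t_i$ be the array representing the linear form $T^i_v$. Jensen's inequality gives $\ell_i^{d-2}\sum(\mathcal L_i\zeta)^2\le\sum\zeta^2$, so $|\mathsf t_i|^2\le\mathcal E_i(w_v^i)$. Moreover, $\mathcal L_i\nabla w$ is the gradient of the block averages of $w$. Hence $\langle\mathsf t_i,\mathsf t_0\rangle=\operatorname{avg}_vw_v^0=|\mathsf t_0|^2$, and
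$$|\mathsf t_i-\mathsf t_0|^2\le\mathcal E_i(w_v^i)-\mathcal E_0(w^0_v).$$

By scaling, $\ell_j^{2\alpha}\mathcal E_i(w_v^i)$ depends on $i,j$ only through $j-i$. Call it $\mathsf e(j-i)$. The last display shows that $\mathsf e$ is nonincreasing, so it has a limit, and
$$\|T_v^i-T^0_v\|_2\le Cs_j\big(\mathsf e(j-i)-\mathsf e(\infty)\big)^{1/2}.\tag{8}$$
Take $i=\max(j-i_1,0)$, with $i_1$ large, and then let $\beta\to\infty$. Uniformly in $j$, $u_v=\text{known}+T_v^0+o(s_j)$ in $L^2$.

**Step 2.** I show that the scores are nearly Gaussian. Let $w$ be admissible and $\mathfrak g$-valued, with $\beta\mathcal E_0(w)\le1$. Identity (6) holds given $\mathcal A$ with the score
$$S^*(w)=\beta\sum_{e\subset B}\langle\nabla w_e,z_e\rangle-s_J^{-1}\sum_V\langle\Theta_V^{-1}\Xi^J_V,\operatorname{avg}_VK_xw_x\rangle.$$
Differentiating with $W^J$ fixed gives
$$\partial_wS^*=\beta\sum_e\langle\nabla w_e,Z_ew_y-w_xZ_e\rangle+s_J^{-2}\sum_V|\operatorname{avg}_VK_xw_x|^2-s_J^{-1}\sum_V\langle\Theta_V^{-1}\Xi^J_V,\operatorname{avg}_VK_xw_x^2\rangle.$$

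By (7), the first sum has mean $\beta\sum|\nabla w|^2+O(\varepsilon^2)$ and variance $O(\max|w|^2)=O(\varepsilon^2)$. The third term is $O(\varepsilon)$ in $L^1$. Replacing $K_x$ by $1$, in the second term or in $S^*$, costs $O(\varepsilon)$ in $L^1$. Thus $\mathbb E|\partial_wS^*-\beta\mathcal E_0(w)|\le C\varepsilon$.

Let $\phi(t)=\mathbb E[\chi e^{\mathrm itS^*}\mid\mathcal A]$. By (6),
$$\phi'(t)=\mathrm i\,\mathbb E[e^{\mathrm itS^*}\partial_w\chi\mid\mathcal A]-t\,\mathbb E[\chi e^{\mathrm itS^*}\partial_wS^*\mid\mathcal A].\tag{9}$$
Let $\mathbf S$ be the vector of scores $S^*(\varepsilon\ell_j^\alpha w_vb)$, with $b$ in an orthonormal basis. Solving (9) for linear combinations of these shifts yields
$$\mathbb E\big|\mathbb E[\chi e^{\mathrm it\cdot\mathbf S}\mid\mathcal A]-e^{-t\cdot\mathsf Ct/2}\,\mathbb E[\chi\mid\mathcal A]\big|\le C\varepsilon(1+|t|^2),\tag{10}$$
for a bounded deterministic covariance $\mathsf C$. By Step 1, $u/s_j=\text{known}+\mathbf S+\mathbf r$, with $\mathbb E|\mathbf r|\le Cn\eta+o(1)$.

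**Step 3.** I pass to total variation. Proposition 1(c) gives $\check\tau_v\Gamma_v=m_j+u_v+O_2(\varepsilon s_j)$. Let $\Pi=\mathrm{Id}-\rho\operatorname{avg}$ within each $J$-block. Given $(\theta,Y,W^J)$, the vector $(\check\Theta_v^{-1}W_v^j)$ is Gaussian with covariance $t_j^2\Pi$ and mean $\text{known}+\Pi(\check\tau_v\Gamma_v)_v$.

Replacing this mean by $\text{known}+s_j\Pi\mathbf S$ costs at most $Cn\eta s_j/t_j+o(1)$. Let $\nu$ be the law of $W^j_{B'}$ obtained by further replacing $\mathbf S$ with an independent $N(0,\mathsf C)$ vector. By (10) and Fourier inversion against the Gaussian noise, the expected supremum of the difference of the rescaled densities tends to zero. The dimension is fixed and the second moments about the known center are bounded. So the expected $L^1$ distance also tends to zero. ∎

### A.3 Proof of Proposition 2

By Jensen's inequality, $\Delta_j(A,B,I)$ is nonincreasing in $B$. Sampling two sets in turn gives
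$$\Delta_j(A_1\cup A_2,B,I)\le\Delta_j(A_1,B,I)+\Delta_j(A_2,B,I\cup A_1).\tag{11}$$
The proof is an induction on $j$, in three steps.

**Step 1.** Let $j=0$, and take $\nu=\operatorname{Law}(\theta_A\mid W^0,\theta_{I\cup A^c})$. This is a product of single-site laws. Let $\theta'$ be a conditionally independent draw from $\nu$, equal to $\theta$ off $A$. Exchanging the roles of $\theta_A$ and $Y$ gives
$$\Delta_0(A,A,I)\le\mathbb E\|\operatorname{Law}(Y\mid\theta)-\operatorname{Law}(Y\mid\theta')\|_{TV}.$$
The Fisher information of an edge is at most $C\beta$, so each edge contributes at most $C\sqrt\beta(|\theta_x-\theta_x'|+|\theta_y-\theta'_y|)$. Also $\mathbb E|\theta_x-\theta_x'|\le2\mathbb E|\theta_x-W_x^0|\le Ct_0$. The total is at most $CR^d\sqrt\beta\,t_0=C/R$, which is below $M^{-d}$ for large $R$.

**Step 2.** Assume the claim at level $j$. Let $A$ be a $(j+1)$-cell, and let $A^+$ be $A$ with $(M-1)/2$ layers of $j$-cells added. I show that $\Delta_j(A,A^+,I)\le M^{-d}/2$. Constants here do not depend on $M$.

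Take $m=\lfloor(M-1)/6\rfloor$ consecutive shells $T_1,\dots,T_m$ in $A^+\setminus A$, numbered inward, each three cells thick. Let $A_k$ be the middle layer of $T_k$. It contains at most $CM^{d-1}$ cells. By (11), there are $\mathcal D_j(T_k,I)$-measurable laws $\nu_k$ such that
$$X_k=\|\operatorname{Law}(\theta_{A_k}\mid\mathcal D_j^+(T_k,I))-\nu_k\|_{TV}\quad\text{satisfies}\quad\mathbb EX_k\le C/M.$$
By the Markov property, $X_k$ depends only on $(\theta,Y,W^j)$ in $T_k$ and its outer vertex boundary. So the $X_k\in[0,1]$ are $1$-dependent, and $\|\sum X_k\|_{d+1}\le C$.

Take two conditionally independent copies of $\mathcal D_j^+(A^+,I)$ given $\mathcal D_j(A^+,I)$. Couple the two resulting posteriors shell by shell. At step $k$, couple the configurations on $A_k$ optimally, given those outside $T_k$. If they agree, use the same configuration everywhere inside, as the Markov property permits. Otherwise complete $T_k$ in each copy and continue. The probability of failing at all steps bounds $\Delta_j(A,A^+,I)$.

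Step $k$ fails with conditional probability at most $p_k+p_k'$. Here $p_k$ is the conditional expectation of $X_k$ given $Y$, $W^j$, $\theta_I$ and the spins on the outer side of $T_k$, and $p'_k$ is the same quantity for the second copy. Each copy has the original joint law.

The dual form of Doob's inequality states that $\|\sum\mathbb E[X_k\mid\mathcal F_k]\|_q\le q\|\sum X_k\|_q$ for nonnegative $X_k$ and any filtration. It gives $\mathbb P(\sum p_k>m/8)\le CM^{-d-1}$. If both $\sum p_k$ and $\sum p'_k$ are at most $m/8$, then at least $m/2$ steps have $p_k+p_k'\le1/2$. Failing at $m/2$ such steps has probability at most $2^{-m/2}$. Hence
$$\Delta_j(A,A^+,I)\le CM^{-d-1}+2^{-m/2}\le M^{-d}/2$$
for large $M$.

**Step 3.** I replace $W^j$ by $W^{j+1}$. Apply Lemma 1 with $J=j+1$, $B=3A$, $B'=A^+$, $\mathcal A=\mathcal D_J^+(B,I)$ and $\chi=1$. There are finitely many shapes.

To obtain admissible functions, test the equation for $w_v^0$ against $\omega w_v^0$. Here $\omega$ vanishes near $v$ and rises from $0$ to $1$ across one layer of $J$-blocks. By the Poincaré inequality in each block, the energy of $w^0_v$ beyond that layer is at most a constant times its energy in that layer and the two adjacent ones. Thus the energy decays geometrically with the distance from $v$.

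The distance from $A^+$ to $B^c$ is at least $R/2$ blocks of level $J$. Cutting off $w^0_v$ at half this distance gives $\eta\le C_Me^{-cR}$. The bound in Lemma 1 is then $C_MR^{2d+1}e^{-cR}+o(1)$. It is below $M^{-d}/2$ for $R$ large and then $\beta$ large.

Finally, sample $W^j_{A^+}$ first and then $\theta_A$. The $\sigma$-field $\sigma(\mathcal A,W^j_{A^+})$ lies between $\mathcal D_j(A^+,I)$ and $\sigma(\mathcal D_j^+(A^+,I),W^{j+1})$. Given $(Y,W^j)$, the variables $W^{j+1}$ are independent of $\theta$. So Step 2 and Jensen's inequality bound the error of the second stage by $M^{-d}/2$. Composing the two reference laws gives $\Delta_{j+1}(A,3A,I)\le M^{-d}$. ∎

### A.4 Proof of Proposition 3

The sum is closed, since $\mathcal K\perp\mathcal N$ and $\mathcal Z$ is finite-dimensional. Suppose that a unit vector $\mathsf d$ is orthogonal to it. I derive a contradiction in three steps.

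**Step 1.** Let $\psi$ be a level-$J$ field such that $\psi_v$ depends only on $\Theta^J_v$ and the data in $v$, and $\|\psi_v\|_4\le2\ell_J^{d/2}$. I show that $\operatorname{dist}(\psi,\mathcal K)\le C\delta_J$.

By equivariance, $\operatorname{Ad}(\Theta_v^J)\psi_v$ is a function of $Y$. Hence $\operatorname{Ad}(\tau_v^J)\psi_v$ is $\mathcal Y$-measurable. For weights $|f_v|\le1$ and an $i$-block $V$ with $i\ge J$, put
$$\Psi^i_V[f]=\sum_{v\subset V}f_v\operatorname{Ad}(k^{i-1}_{v_{i-1}}\cdots k^J_v)\psi_v,\qquad a_i=\ell_i^{-d/2}\sup_f\|\Psi^i_V[f]\|_2.$$
These variables are independent over $V$. They are centered: their means are $\operatorname{Ad}$-invariant, and $\operatorname{Ad}$ does not change central components.

Trivially $\|\Psi_V^i\|_4\le2\ell_i^{d/2}(\ell_i/\ell_J)^{d/2}$. Hölder's inequality with the $L^{32}$ bound on $k^i$, interpolation between $L^2$ and $L^4$, and $d/16\le3\alpha/8$ give
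$$\ell_i^{-d/2}\|(\operatorname{Ad}k^i_V-1)\Psi^i_V\|_2\le C\delta_ia_i^{7/8}(\ell_i/\ell_J)^{d/16}\le C\delta_Ja_i^{7/8}(\ell_i/\ell_J)^{-3\alpha/8}.$$
So $a_i$ is bounded. The fields $\Psi^i[1]$ converge in $\mathcal H$ to some $\psi^\infty$ within $C\delta_J$ of $\psi$.

The same bound holds with $\tau_V^i$ in place of $k_V^i$. Telescope up to the first level with $\ell_i\ge L$. This shows that $\psi^\infty[F]$ differs by $o(1)$ in $L^2$ from $L^{-d/2}\sum_vF(x_v/L)\operatorname{Ad}(\tau_v^J)\psi_v$. Thus $\psi^\infty\in\mathcal K$.

**Step 2.** Choose a smooth block field $\varphi$ with $\|\varphi-\mathsf d\|\le\eta_0$, where $\eta_0$ is small in terms of $M$, $R$ and $\beta$. Let $B$ be a $J$-block, with $J$ large, and put $X=\ell_J^{-d/2}\sum_{v\subset B}\varphi_v$. By independence, $\|X\|_4\le2$ for large $J$. Choose $j$ such that $B$ is a $(j+1)$-cell.

Let $\pi:\mathfrak g\to\mathfrak g$ be a smooth $1$-Lipschitz truncation with $|\pi|\le T$ and $\|\pi(X)-X\|_1\le C/T$. I show that $\pi(X)$ is nearly $\mathcal D_j(B,\emptyset)$-measurable.

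Since $\mathsf d\perp\mathcal N_J$, we have $\|X-\mathbb E[X\mid\mathcal Y_{B^\circ}]\|_2\le\eta_0$. Let $B_1$ and $A$ be $B$ with one and two outer layers of $j$-cells removed. Then $\pi(X)$ is within $\eta_0$ of its conditional expectation given $\mathcal D_j^+(B_1,\emptyset)$.

Restricting the sum $X$ to $A$ changes it by $O_2(M^{-1/2})$. Apply Proposition 2 and (11) to the outer layer of cells of $A$, and use the Markov property inside. This gives $\Delta_j(A,B_1,\emptyset)\le C/M$. Therefore
$$\big\|\pi(X)-\mathbb E[\pi(X)\mid\mathcal D_j(B,\emptyset)]\big\|_1\le C(\eta_0+M^{-1/2}+T/M),\tag{12}$$
with $C$ independent of $M$.

**Step 3.** I remove the dependence on $W^j$. Use Lemma 1 with $B'=B$, $I=\emptyset$, $\mathcal A=\mathcal D_J(B,\emptyset)$ and $w_v=w_v^0$. The function $\chi$ is a coordinate of $\pi(X)/T$.

To check the hypothesis, let $w=\varepsilon\ell_j^\alpha w_v^0b$. Independence of the blocks of $\varphi$ and (7) give $\operatorname{Var}(\partial_wX)\le C_\varphi\operatorname{avg}_B|w|^2\to0$ as $J\to\infty$. Integration by parts gives
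$$\mathbb E\,\partial_wX=s_j^{-1}\mathbb E[X\langle b,T_v^0\rangle].$$
By (8), I may replace $T_v^0$ by $T_v^{j-i_1}$, at a cost that vanishes as $i_1\to\infty$, uniformly in $J$. For fixed $i_1$, the coefficients of $z$ in $T_v^{j-i_1}$ are asymptotically constant, in each direction, on each block of $\varphi$.

The covariance per unit volume of $\varphi$ and $\mathsf z_k$ is a matrix commuting with $\operatorname{Ad}$. It is $O(\eta_0\varepsilon)$ because $\mathsf d\perp\mathcal Z$. Hence $\limsup_J\mathbb E|\partial_wX|\le C_{M,R}\eta_0<\varepsilon$, as required.

Apply Lemma 1 to $\chi$ and to the constant $1$. For large $\beta$, it shows that $\mathbb E[\pi(X)\mid\mathcal A,W^j_B]$ is within $T/M$ of $\mathbb E[\pi(X)\mid\mathcal A]$ in $L^1$. By Proposition 1(c), replacing $W^J_B$ with $\Theta^J_Bm_J+s_J\Xi^J_B$ changes its joint law with $(\theta,Y)$ by $O(\varepsilon)$ in total variation.

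Let $X^*=\mathbb E[X\mid\Theta_B^J,\ Y\text{ in }B]$. Together with (12), these facts give
$$\|X-X^*\|_1\le C(1/T+\eta_0+M^{-1/2}+T/M)+C_MT\varepsilon.$$
Also $\|X-X^*\|_4\le4$. Choose $T$ before $M$. Interpolation then gives $\|X-X^*\|_2\le1/2$.

Apply Step 1 to the translates of $\ell_J^{d/2}X^*$. It follows that $\operatorname{dist}(\mathsf d,\mathcal K)\le\eta_0+1/2+C\delta_J<1$. This contradicts $\mathsf d\perp\mathcal K$. ∎

### A.5 Proof of Theorem 1

The proof has four steps, and $\beta$ is fixed throughout.

**Step 1.** I represent $\Phi$ by an element of $\mathcal H$. Let $\xi^i_k\in\mathcal H$ be the field obtained by summing $\ell_i^{d-1}z_e^i$ over level-$i$ edges of direction $k$. By Proposition 1(b) and (3), $\|\xi_k^{i+1}-\xi_k^i\|\le C\varepsilon^2\ell_i^{-\alpha/2}$. So $\xi_k^i$ has a limit $\xi_k$, and $\|\xi_k-\mathsf z_k\|\le C\varepsilon^2$.

Let $\mathsf m u=P(um_\infty)$ for $u\in\mathfrak g$, so that $\mathsf m=\mathrm{Id}+O(\varepsilon^2)$. I claim that, for $F\in C_c^\infty(\mathbb R^d;\mathbb R^d)$,
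$$-L^{-1-d/2}\sum_x(\operatorname{div}F)(x/L)\,\Phi_x\equiv\mathsf m\sum_k\xi_k[F_k].\tag{13}$$

Fix a large $n$, and choose $j$ with $\ell_j\le L/n<\ell_{j+1}$. On each $j$-block, replace $\operatorname{div}F$ by the sum of the backward difference quotients at the block centers. By Proposition 1(d), this changes the left side by a constant plus $O_2(1/n)$. Summation by parts turns it into
$$L^{-d/2}\ell_j^{d-1}\sum_{v,k}F_k(x_v/L)\big(\operatorname{avg}_{v+e_k}\Phi-\operatorname{avg}_v\Phi\big).$$
The number of terms is bounded as $L\to\infty$.

By Proposition 1,
$$\operatorname{avg}_v\Phi=P(\tau_v^j\Gamma_v)=Pm_j+\mathsf mP\tau_v^j+o(\ell_j^{-\alpha})\quad\text{in }L^2.$$
Also $\tau_v^jZ^j_{vw}(\tau_w^j)^{-1}$ is $\mathcal Y$-measurable. By (1), each difference of averages is therefore $\mathsf mz^j_{v,v+e_k}$, up to a $\mathcal Y$-measurable term and $o(\ell_j^{-\alpha})$.

Replace $z^j$ by $\mathcal L_{j-i}z^i$, using Proposition 1(b). The resulting sum is $\mathsf m\sum_k\xi_k^i[F_k]+O_2(1/n)+o(1)$. Letting $L\to\infty$, then $i\to\infty$, and then $n\to\infty$ proves (13).

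**Step 2.** I identify $\xi$. Let $\bar{\mathsf z}_k$ be the projection of $\mathsf z_k$ onto $\mathcal N^\perp$. The model and the centered blocks are invariant under permutations and reflections of the coordinates. So the covariance per unit volume of $\bar{\mathsf z}_k$ and $\bar{\mathsf z}_l$ is $\delta_{kl}\Upsilon$, for an $\operatorname{Ad}$-invariant $\Upsilon\ge0$. By Proposition 3,
$$\xi_k=\kappa_k+\varphi_k+\sum_lA_{kl}\bar{\mathsf z}_l,\qquad\kappa_k\in\mathcal K,\quad\varphi_k\in\mathcal N.$$

If $\operatorname{div}F=0$, then (13) gives $\sum_k\xi_k[F_k]\equiv0$. This sum is therefore asymptotically orthogonal to $\sum_k\varphi_k[F_k]$. Hence $\int\|\sum_kF_k(x)\varphi_k\|^2dx=0$ for every such $F$, and all $\varphi_k$ vanish.

By (6), the same sum is asymptotically uncorrelated with $\sum_l\bar{\mathsf z}_l[\partial_lH]$ for real $H\in C_c^\infty$. Thus
$$\sum_{k,l}A_{kl}\Upsilon\int F_k\,\partial_lH=0.$$
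In Fourier variables, $\sum_{k,l}A_{kl}\Upsilon\,p_kq_l=0$ whenever $p\perp q$. So $A_{kl}\Upsilon=\delta_{kl}A\Upsilon$ with $A=A_{11}$, and
$$\xi_k=\kappa_k+A\bar{\mathsf z}_k.\tag{14}$$

**Step 3.** I prove conditional normality. Let $f\in C_c^\infty(\mathbb R^d;\mathfrak g)$. Extend $H=(-\Delta_\Omega)^{-1}f$ to a smooth compactly supported function. Put
$$H'=(\mathsf mA)^{\mathsf T}H,\qquad w_x=\beta^{-1}L^{1-d/2}H'(x/L)1_{\Lambda_L}(x).$$
Then $\max|w|\le CL^{1-d/2}$ and $\max|\nabla w|\le CL^{-d/2}$.

Fix a level $i$. Let $\mathcal G$ be generated by $Y$ and the spins outside the interiors of the $i$-blocks contained in $\Lambda_L$. Put $\bar S=\mathbb E[S(w)\mid\mathcal G]$. This conditional expectation subtracts the projection of each $\mathsf z_k$ on $\mathcal N_i$, up to $o(1)$.

Apply (13) and (14) to the gradient of each coordinate of $H$. Terms outside $\Lambda_L$ are $\mathcal Y_{\Lambda_L}$-measurable, and blocks at the boundary contribute variance $O(1/L)$. Also $\mathbb E[\bar S\mid\mathcal Y_{\Lambda_L}]=0$ by (6). Hence
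$$\lim_{i\to\infty}\limsup_{L\to\infty}\|(h_L,f)-\bar S\|_2=0.$$

For smooth $\mathcal G$-measurable $\chi$, (6) holds with $\bar S$ in place of $S(w)$. In particular, $\mathbb E\,\partial_w\bar S=\mathbb E\bar S^2$. Now $\partial_w\bar S$ is a sum of $O(L^d)$ terms with finite range of dependence, each bounded by $C_iL^{1-d}$. Its variance is $O(L^{2-d})$, which tends to zero. Equation (9), with $\chi=1$, gives
$$\mathbb E[e^{\mathrm it\bar S}\mid\mathcal Y_{\Lambda_L}]-e^{-t^2\mathbb E\bar S^2/2}\to0\quad\text{in }L^1.$$

Let $i\to\infty$. The conditional characteristic function of $(h_L,f)$ converges in probability to that of a centered normal law with variance
$$\int_\Omega\sum_k\langle\partial_kH,\Sigma_\beta\partial_kH\rangle,\qquad\Sigma_\beta=\mathsf mA\Upsilon(\mathsf mA)^{\mathsf T}.$$
Integration by parts shows that this is the stated variance.

**Step 4.** Replace $\mathsf m\xi_k$ by $\mathsf z_k$ in (13). This changes the limiting standard deviation by $O(\varepsilon^2)\|\nabla H\|_{L^2}$. For $H\in C_c^\infty(\Omega;\mathfrak g)$, the new statistic is conditionally centered by (6), and it is built from independent variables with covariance $\varepsilon^2(\mathrm{Id}+O(\varepsilon^2))$. So $\beta\Sigma_\beta=\mathrm{Id}+O(\varepsilon)$.

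Finally, Proposition 1(d) bounds the second moment of the Fourier transform of $h_L$, uniformly in $L$ and in the frequency. Hence $\sup_L\mathbb E\|h_L\|^2_{H^{-s'}}<\infty$ for $s'>d/2$. The supports lie in $\bar\Omega$, so the conditional laws are tight in probability on $H^{-s}$ for $s>s'$. Step 3 and the Cramér–Wold device identify the limit. ∎

### A.6 Proof of Theorem 2

Let $r=\beta^{1/d}$. Let $g^x$ be $\mathsf G(\cdot-x)$ multiplied by a smooth cutoff between the radii $r/2$ and $r$. The standard bounds $\mathsf G(y)\le C|y|^{2-d}$ and $|\nabla\mathsf G(y)|\le C|y|^{1-d}$ give
$$\sum|\nabla g^x|\le Cr,\qquad\|\nabla(g^x-\mathsf G(\cdot-x))\|_{\ell^2}\le Cr^{-\alpha}.$$
They also give $-\Delta g^x=1_{\{x\}}-f$, where $|f|\le Cr^{-d}$ and $f$ is supported in a cube of side $Cr$.

Now $\Phi_x=\sum\nabla g^x\,\nabla\Phi+\sum f\Phi$. By (1), $\nabla\Phi_e-z_e$ is $\mathcal Y$-measurable up to $O_2(\varepsilon^2)$. By Proposition 1(d), $\sum f\Phi$ is constant up to $O_2(\varepsilon r^{-\alpha})$. Since $\varepsilon r=r^{-\alpha}=\beta^{-\gamma}$, and $\sum\nabla g^x\,z$ is conditionally centered by (6),
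$$\tau^0_x-\mathbb E[\tau^0_x\mid\mathcal Y_\Lambda]=\sum_e\nabla g^x_e\,z_e+O_2(\varepsilon\beta^{-\gamma}).$$
The same holds for $\tau_x^0(\tau^0_y)^{-1}$, with $g^x-g^y$ in place of $g^x$.

The estimator $\hat\theta$ is $\mathcal Y_\Lambda$-measurable and $\theta_x=\hat\theta_x\tau_x^0$. Therefore
$$\mathbb E\operatorname{tr}\sigma_x=\mathbb E\big|\mathbb E[\theta_x\mid\mathcal Y_\Lambda]\big|^2=N-\big\|\tau^0_x-\mathbb E[\tau^0_x\mid\mathcal Y_\Lambda]\big\|_2^2.$$
The two-point function satisfies the same identity with $\theta_x\theta_y^{-1}$ and $\tau^0_x(\tau_y^0)^{-1}$.

The Dirichlet energies of $\mathsf G(\cdot-x)$ and $\mathsf G(\cdot-x)-\mathsf G(\cdot-y)$ are $\mathsf G(0)$ and $2(\mathsf G(0)-\mathsf G(x-y))$. Since $\mathbb E|z_e|^2=\beta^{-1}\dim G+O(\beta^{-2})$, both expansions follow. ∎
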